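# A general surface of degree at least 11 in $\mathbb P^3$ is Kobayashi hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge 11$, the surfaces in a nonempty Zariski-open family of surfaces of degree $d$ in $\mathbb P^3$ are Kobayashi hyperbolic, and their curves satisfy a uniform inequality $2g-2\ge\varepsilon\deg$. Hyperbolicity on a Zariski-open set was proved for $d\ge18$ by Xie and Zhao and for $d\ge15$ by Cui, Hou, Liu and Xie. Our proof compares two estimates for the conormal bundles of the differential equation satisfied by entire curves. Its only numerical input is a short table of harmonic sums.

## 1. Introduction

"General" means outside a proper Zariski-closed set, and "very general" means outside a countable union of such sets. Kobayashi's conjecture predicts that a general surface of degree $d\ge5$ in $\mathbb P^3$ is hyperbolic.

A very general such surface contains no rational or elliptic curve (Clemens [3], Xu [18]). It is hyperbolic for $d\ge36$ (McQuillan [12]), $d\ge21$ (Demailly–El Goul [7]), $d\ge18$ (Păun [14]) and $d\ge17$ (Hou–Huynh–Merker–Xie [9]). Xie and Zhao [17] replaced "very general" by "general" for $d\ge18$. Using their method and large computer calculations, Cui, Hou, Liu and Xie [4] reached general surfaces of degree $d\ge15$. This is the Riemann–Roch threshold for invariant $2$-jet differentials, and the best bound for general surfaces that I could verify in the literature.

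The very recent preprint [19] treats Kobayashi's conjecture in arbitrary dimension by bounding the size of the exceptional family. I have had access only to excerpts of it, so I cannot compare its degree bound or its notion of genericity with those below. Nothing from it is used.

Let $S_e$ be the space of forms of degree $e$ in $X_0,\dots,X_3$ over $\mathbb Q$, and put $n_e=\binom{e+3}3$. Let $\mathcal P\subset S_d\otimes\mathbb C$ parametrize smooth surfaces $X_F$, with universal family $\mathcal X\to\mathcal P$.

**Theorem 1.** *For every $d\ge11$ there are a nonempty Zariski-open set $U\subset\mathcal P$ and $\varepsilon>0$ such that, for every $F\in U$:*

*(a) $X_F$ is Kobayashi hyperbolic; in particular, it contains no rational or elliptic curve;*

*(b) every integral curve $C\subset X_F$ of geometric genus $g$ satisfies $2g-2\ge\varepsilon\deg C$.*

The constant in (b) is uniform on the noncompact set $U$, so (b) is not a formal consequence of (a). Neither $U$ nor $\varepsilon$ is effective, and the degrees $5\le d\le10$ are not treated. The new ingredient is the following.

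**Theorem 2.** *Let $d\ge11$. There are $\varepsilon>0$ and a nonzero section $\omega$ of $\operatorname{Sym}^e\Omega_{\mathcal X/\mathcal P}\otimes\mathcal O(e')$, for some $e\ge1$ and $e'$, such that $f^*\omega=0$ whenever $f$ is an entire curve in a fibre, or the normalization of an integral curve $C$ in a fibre with $0<2g-2<\varepsilon\deg C$.*

*Theorem 2 implies Theorem 1.* We use two results of [17] about a smooth projective family of surfaces of general type with a nonzero twisted relative symmetric differential $\omega$.

* If $\omega$ annihilates every entire curve in every fibre, and a very general fibre has no rational or elliptic curve, then a general fibre is hyperbolic [17, Theorem D]. This result rests on McQuillan's theorem [11].
* Over a nonempty Zariski-open set, the integral curves annihilated by $\omega$ satisfy $\deg C\le c(g+1)$ for a constant $c$. This is [17, Theorem 6.1.1]: the open set constructed in its proof does not depend on $g$, and the explicit bound from [17, §5] used there is linear in $g$.

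The first result and the Clemens–Xu theorem give (a). All curves then have $g\ge2$, and the second result gives (b) after decreasing $\varepsilon$. ∎

**Method.** If Theorem 2 fails, a limit of curves produces a differential field with a product formula (§2). The curves satisfy an algebraic differential equation of order $r\ge2$. Let $\mu_k$ be the maximal slope of the conormal bundle of this equation in the space of $k$-jets. Counting Green–Griffiths jet differentials gives $r\le3$ and lower bounds for $\mu_k$ (§3). Deforming the surface gives an upper bound for $\sum_{k\le J}\max(\mu_k,0)$ that is linear in $J$ (§4), in a range of $J$ determined in §§5–6. The two bounds are incompatible (§7).

The upper bound uses the linear syzygies of Clemens, Ein and Voisin [3, 16]. It replaces Siu's slanted vector fields [15], whose pole order grows with the jet order. The probabilistic count in §3 follows the viewpoint of Demailly [6]. The limit in §2 is a globally valued field in the sense of [1], and §5 is modelled on McQuillan's refined tautological inequality [11].

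From now on $d\ge11$, $\kappa=d-4$, and **we assume that Theorem 2 is false**.

## 2. A differential field with a product formula

### 2.1. The field

Write $F=\sum F_\alpha X^\alpha$ and $(x,y,z)=(X_1,X_2,X_3)/X_0$. Enumerate the nonzero polynomials $q_1,q_2,\dots$ in $\mathbb Q[F_\alpha,x,y,y_1]$. For $e'\gg e\gg0$,
$$X_0^{e'}\,(q_1\cdots q_n)(F_\alpha,x,y,dy/dx)\,dx^e$$
is a nonzero twisted symmetric differential. It annihilates curves in $X_0=0$ and curves on which $x$ is constant. By assumption it fails to annihilate some $f_n:Y_n\to X_{F_n}$. Here either $Y_n=\mathbb C$, or $Y_n$ is compact and $0<2g_n-2<\deg f_n/n$. We may assume that the same case occurs for all $n$.

Suppose a countable ring maps to the meromorphic functions on each $Y_n$. After passing to a subsequence, each element vanishes either for all large $n$ or for no large $n$. The elements of the first kind form a prime ideal. Call the fraction field of the quotient the *limit field*.

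Let $K_1$ be the limit field generated by $F_\alpha,x,y,z$ and all $y_j=d^jy/dx^j$. In $K_1$, the elements $F_\alpha,x,y,y_1$ are algebraically independent. So $K_1$ contains $K_0=\mathbb Q(F_\alpha)$ and the function field of the generic surface $X$ over $K_0$. Let $r\in\{2,3,\dots,\infty\}$ be the first index such that $y_r$ is algebraic over $K_0(X)(y_1,\dots,y_{r-1})$. If $r<\infty$, then $K_1/K_0$ is finitely generated of transcendence degree $r+1$.

Next we choose derivations. If $Y_n=\mathbb C$, precompose $f_n$ with a nonconstant polynomial and take $\partial=d/dt$. If $Y_n$ is compact, take $\partial=d/\alpha_n$ for a meromorphic $1$-form $\alpha_n$. These choices do not affect $K_1$.

In both cases we can prescribe the values of $\partial x\neq0,\partial^2x,\dots,\partial^qx$ at a general point. In the compact case, Riemann–Roch allows this with at most $2g_n+q$ zeros of $\alpha_n$. Let $q$ tend to infinity slowly with $n$, and avoid successively the countably many polynomial relations over $K_1$. Then $\alpha_n$ has $o(\deg f_n)$ zeros, and the elements $x^{(j)}=\partial^jx$, $j\ge1$, are algebraically independent over $K_1$ in the limit field
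$$K=K_1(x',x'',\dots).$$

Thus $(K,\partial)$ is a countable differential field. Its field of constants $K^\partial$ contains $K_0$. It comes with the point $p=(1:x:y:z)\in X(K)$.

### 2.2. Valuations

**Proposition 3.** *There is a finite measure space $\Omega$ of real valuations of $K$, all trivial on $K^\partial$, with the following properties. For $g\in K^*$, the function $v\mapsto v(g)$ is integrable and $\int v(g)=0$. The valuation rings satisfy $\partial O_v\subset O_v$. Finally,*
$$\int\max\{0,-v(x),-v(y),-v(z)\}=1.\tag{1}$$

*Proof.* If $Y_n$ is compact, consider the functions $v=\operatorname{ord}_t$, $t\in Y_n$, with counting measure. If $Y_n=\mathbb C$, choose a radius $R$ and consider:

* the functions $v=\log(R/|t|)\operatorname{ord}_t$ for $|t|<R$, with counting measure (the factor is $\log R$ at $t=0$);
* the functions $v(g)=-\log|g(t)|$ for $|t|=R$, with normalized arc length.

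Let $T_n$ be the integral in (1) for these data. It is the degree of $f_n$, or its Nevanlinna characteristic.

Enumerate $K^*=\{g_i\}$. After passing to a subsequence, $g_1,\dots,g_n$ define nonzero meromorphic functions on $Y_n$. There are constants $c_i\ge1$, depending only on an expression for $g_i$, such that $\int|v(g_i)|\le c_iT_n$ for $i\le n$. Moreover, for fixed $g,g_*\in K^*$, each of the following has integral $o(T_n)$ whenever it is defined:
$$v(g),\qquad |v(gg_*)-v(g)-v(g_*)|,\qquad \bigl(\min(v(g),v(g_*))-v(g+g_*)\bigr)_+,$$
$$\bigl(2\min(0,v(g))-v(\partial g)\bigr)_+,\qquad |v(g)|\ \text{ when }\partial g=0.$$
In the compact case, these assertions follow from the bound on the zeros of $\alpha_n$. In the entire case, they follow from Jensen's formula and the lemma on the logarithmic derivative, on choosing $R=R_n$ large and outside a set of finite measure.

Put $\|v\|=\sum_{i\le n}2^{-i}c_i^{-1}|v(g_i)|$. Multiply our measure by $\|v\|/T_n$ and push it forward by $v\mapsto(v(g_i)/\|v\|)_{i\le n}$, extended by zeros. This gives measures of mass at most $1$ on the compact metrizable space $\prod_i[-2^ic_i,2^ic_i]$. Take a weak limit along a subsequence.

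For a continuous positively homogeneous function of finitely many coordinates, the integral against the limit is the limit of the original integrals divided by $T_n$. This gives (1) and the product formula. It also shows that the four nonnegative expressions above vanish almost everywhere. Discard the resulting countably many null sets. ∎

### 2.3. Bundles

A *bundle* is a finite-dimensional $K$-space $V$ with $O_v$-lattices $V_v$, spanned by a fixed basis on each part of a finite measurable partition of $\Omega$. Subspaces, quotients, duals and tensor products inherit this structure. An element is *integral at $v$* if it lies in $V_v$. A *morphism* is a linear map preserving the lattices.

For a nonzero element $s$ of a line bundle, let $v(s)$ be the valuation of its coordinate in a basis of the lattice. Define $\deg V=\int v(s)$ for $0\ne s\in\det V$. Degree is additive for subspaces and quotients, and it does not decrease under bijective morphisms. Hence a bundle spanned by everywhere integral elements has degree at least $0$.

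These are adelic vector bundles on a proper adelic curve of characteristic zero without archimedean places. We use two standard facts [2, §4.3 and Chapter 7].

* Harder–Narasimhan filtrations exist and are preserved by morphisms. We write $V^{\ge\lambda}$ for the part with slopes at least $\lambda$.
* Maximal slopes add under tensor products. In particular, $\mu_{\max}(\operatorname{Sym}^bV)\le b\,\mu_{\max}(V)$.

For $g\in K$, put $g(\tau)=\sum\partial^ig\,\tau^i/i!$. This embeds $K$ in $K[[\tau]]$ and $O_v$ in $O_v[[\tau]]$. Tensoring through these embeddings, define
$$J^\infty V=V\otimes_KK[[\tau]],\qquad J^kV=J^\infty V/\tau^{k+1},\qquad u(\tau)=u\otimes1\quad(u\in V).$$
We regard these as $K$-spaces through the *constant* series. With the lattices $V_v\otimes O_v[\tau]/\tau^{k+1}$, the space $J^kV$ is a bundle, filtered by $k+1$ copies of $V$. Thus
$$\deg J^kV=(k+1)\deg V,\qquad \mu_{\max}(J^kV)\le\mu_{\max}(V).$$

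Let $\nabla=\partial-\partial_\tau$ on $K[[\tau]]$, where $\partial$ acts on coefficients. Its kernel consists of the series $g(\tau)$, so it extends to $J^\infty V$. We also recall that a $\partial$-stable subspace of $K^n$ has a basis in $(K^\partial)^n$, namely its reduced echelon basis.

The point $p$ extends to an $O_v$-point of $X$ for every $v$. Hence vector bundles on $X$ pull back to bundles. Write $\mathcal O(1)$, $T$, $T_X$ for the pullbacks of $\mathcal O(1)$, $T_{\mathbb P^3}$, $T_X$. By (1), their degrees are $1$, $4$, $-\kappa$.

The vector $\partial p\in T_X$ is everywhere integral. Let $L$ be the line it spans, and put
$$\rho=\deg L\ge0,\qquad \nu=T_X/L,\qquad N=T/L.$$
Since $X$ is smooth, the sequence
$$0\to\nu\to N\xrightarrow{dF}\mathcal O(d)\to0$$
is exact on lattices. We have $\deg\nu=-\kappa-\rho$ and $\deg N=4-\rho$.

**Lemma 4.** *(a) No nonzero form of degree less than $d$ with coefficients in $K^\partial$ vanishes at $p$.*

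*(b) $\rho\le4/3$.*

*(c) For every integrable $\psi\ge0$ and every $\epsilon>0$, there is a nonzero $h\in S_1$ with $\int\min(v(h),\psi)<\epsilon$. Here $v(h)$ is the valuation of $h(p)\in\mathcal O(1)$.*

*Proof.* (a) Otherwise $K^\partial(x,y,z)$ is the function field of a smooth projective curve $Y$ over $K^\partial$. It is geometrically integral, since $K^\partial$ is algebraically closed in $K$. The derivation gives a nonzero integral element of the pullback of $T_Y$, so the pullback of $K_Y$ has degree at most $0$. If $K_Y$ were ample, some $K_Y^{\otimes q}(-1)$ would have a nonzero section, contradicting $\deg\mathcal O(1)=1$. Hence $Y$ has genus at most $1$. Embedding the countable field $K^\partial$ in $\mathbb C$ with $F$ very general contradicts the Clemens–Xu theorem.

(b) By (a), the Wronskian of the homogeneous coordinates is a nonzero element of $\mathcal O(4)$. In affine coordinates $z_1,z_2,z_3$ integral at $v$, it equals $\pm\operatorname{Wr}(\partial z_i)=\pm g^3\operatorname{Wr}(\partial z_i/g)$ for any $g\neq0$. Taking $v(g)=\min v(\partial z_i)$ and integrating gives $4\ge3\rho$.

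(c) Take $M$ linear forms, any four of them independent. At each $v$, at most three have positive valuation. So the sum of the $M$ integrals is at most $3\int\psi$. Let $M\to\infty$. ∎

## 3. Lower bounds for conormal slopes

The Taylor series $\gamma=p(\tau)$ defines a $K$-point $\gamma_k$ of the space $J_kX$ of parametrized $k$-jets. It extends to an $O_v$-point for every $v$, and the tangent bundle of $J_kX$ pulls back to $J^kT_X$. Let
$$C_k\subset(J^kT_X)^*$$
be the span of the differentials of the local functions on $J_kX$, defined over $K_0$, that vanish at $\gamma_k$. It is nonzero exactly when $k\ge r$. Put $\mu_k=\mu_{\max}(C_k)$, with $\mu_k=-\infty$ for $k<r$, and $\mu_k^+=\max(\mu_k,0)$.

**Lemma 5.** *The sequence $\mu_k$ is nondecreasing, and $C_J$ has a subspace of degree at least $\sum_{k\le J}\mu_k^+$.*

*Proof.* The inclusion $C_k\subset C_{k+1}$ is a morphism, so $C_k^{\ge\lambda}\subset C_{k+1}^{\ge\lambda}$.

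Let $\phi'$ denote the total derivative of a function $\phi$ on jets. The rule $\partial(g\,d\phi)=\partial g\,d\phi+g\,d\phi'$ sends $C_k$ to $C_{k+1}$ and preserves lattices. It raises the jet order of a nonzero element by exactly one. The induced map
$$C_k^{\ge\lambda}\to C_{k+1}/C_{k+1}^{\ge\lambda}$$
is $K$-linear. It is therefore a morphism, and comparison of slopes shows that it is zero.

Consequently, if $C_k^{\ge\lambda}\neq0$, then $C_{k+1}^{\ge\lambda}$ is strictly larger. Thus $\dim C_J^{\ge\lambda}\ge\#\{k\le J:\mu_k\ge\lambda\}$. Now use $\deg C_J^{\ge0}=\int_0^\infty\dim C_J^{\ge\lambda}\,d\lambda$. ∎

Put $H_k=\sum_{j\le k}j^{-1}$, $\beta_k=\sum_{j\le k}j^{-2}$ and $M_k=H_k^2+\beta_k$. Define
$$Q_2(k,\lambda)=(\kappa-\lambda)^2\bigl(H_k^2+\tfrac12\beta_k\bigr)+2\lambda(\kappa-\lambda)(M_{2k}-M_k)+\tfrac32\lambda^2\beta_k,$$
$$Q_3(k,\lambda)=\bigl(\tfrac32\kappa+(\kappa-\lambda)(H_k-\tfrac32)\bigr)^2+\tfrac58\kappa^2+\tfrac12\bigl((\kappa-\lambda)^2+3\lambda^2\bigr)(\beta_k-\tfrac54),$$
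$$\Delta(k)=\tfrac12(3\kappa^2+16\kappa+24)\beta_k .$$

**Proposition 6.** *We have $r\le3$. If $k\ge r$, $0\le\lambda\le\kappa$ and $Q_r(k,\lambda)>\Delta(k)$, then $\mu_k>\lambda$.*

*Proof.* Fix any $k\ge1$ and $\lambda\in[0,\kappa]$ with $\mu_k\le\lambda$. Let $E$ be the vector bundle on $X$ of Green–Griffiths jet differentials of order $k$ and weight $w$ [8]. In local coordinates, it has as a basis the monomials $\prod (x^{(j)})^{A_j}(y^{(j)})^{B_j}$ with $\sum j(A_j+B_j)=w$.

Put $\ell_j=A_j+B_j$, $A=\sum A_j$, $B=\sum B_j$ and $\ell=A+B$. The lexicographic order on $(\ell_k,\dots,\ell_1)$ gives an increasing filtration of $E$ with graded pieces $\bigotimes_j\operatorname{Sym}^{\ell_j}\Omega_X$.

*Step 1: a negative twist forces a multiplicity.* Let $0\ne P\in H^0(X,E(-t))$. Let $b=\operatorname{mult}P$ be its order of vanishing at $\gamma_k$ as a section of $\mathcal O(-t)$ on $J_kX$. Its leading Taylor term is a nonzero element of $\operatorname{Sym}^bC_k\otimes\mathcal O(-t)$. This term is everywhere integral, because its coefficients are partial derivatives of $P$ evaluated at an $O_v$-point. Hence
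$$t\le\lambda\operatorname{mult}P.\tag{2}$$
Let $E_t\subset E$ be the saturated subsheaf defined at the generic point by (2). Then $H^0(E(-t))=H^0(E_t(-t))$.

*Step 2: leading terms.* Let $I=\{1\}\cup\{j:r\le j\le k\}$. Decompose the graded pieces of $E$ into summands
$$\operatorname{Sym}^a\Omega_X\otimes K_X^{\otimes b}\otimes\bigotimes_{j\notin I}\operatorname{Sym}^{\ell_j}\Omega_X,\qquad a+2b=\sum_{j\in I}\ell_j.\tag{3}$$
We claim that the leading term of a rational section $P$ involves only summands with $b\ge\operatorname{mult}P$.

If $k<r$, then $\operatorname{mult}P=0$ and there is nothing to prove. Otherwise the chain rule gives
$$y^{(j)}=y_1x^{(j)}+R_j(x^{(r)},\dots,x^{(j-1)}),\qquad r\le j\le k,$$
where the $R_j$ are polynomials over $K'=K_1(x',\dots,x^{(r-1)})$. Substitute in $P$ the values of the variables of orders $1,\dots,r-1$. These values are algebraically independent over $K_0(X)$. Since $x^{(r)},\dots,x^{(k)}$ are independent over $K'$, the resulting polynomial vanishes to order at least $\operatorname{mult}P$ along the $K'$-variety defined by the displayed equations.

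Rescale the variables of order $j\ge r$ by $\epsilon^{-c_j}$, with $1\ll c_r\ll\dots\ll c_k$, and let $\epsilon\to0$. The variety degenerates to $\{y^{(j)}=y_1x^{(j)}\}$. The polynomial degenerates to its part with $(\ell_k,\dots,\ell_r)$ maximal. This part therefore vanishes to order at least $\operatorname{mult}P$ along the locus where the matrix with columns $(x^{(j)},y^{(j)})$, $j\in I$, has rank at most one. So does each of its multihomogeneous components.

This vanishing condition is invariant under $GL_2\times GL_{|I|}$. By Cauchy's formula, the polynomial ring of the matrix is multiplicity free under this group. Its highest weight vectors are $(x')^a(x'y^{(r)}-y'x^{(r)})^b$, which vanish to order exactly $b$ along the rank-one locus (compare [5]). This proves the claim.

*Step 3: counting sections.* Extend scalars from $K_0$ to $\mathbb C$. Since $K_X=\mathcal O(\kappa)$ is ample, $\Omega_X$ is semistable (Bogomolov, Yau). By [13], its restriction to a very general curve $Y\in|\mathcal O(q)|$ is semistable, for a fixed large $q$. Each summand (3), twisted by $\mathcal O(-t)$, is then semistable on $Y$ of slope $qd(\kappa\ell/2-t)$. A semistable bundle of slope $\sigma$ on a curve has $h^0\le(\sigma_++1)\cdot\operatorname{rank}$.

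By Step 1,
$$h^0(E(-t))-h^0(E(-t-q))\le h^0(Y,E_t(-t)|_Y).$$
By Step 2, the graded pieces of $E_t$ inject into sums of summands with $\lambda b\ge t$. The same holds after restriction to the very general $Y$. Sum over $t=1,1+q,\dots$, noting that $\lambda b\le\kappa\ell/2$. This gives
$$\frac{h^0(E(-1))}{\operatorname{rk}E}\le\frac d2\operatorname{Av}\bigl[(\kappa\ell/2)^2-(\kappa\ell/2-\lambda b)^2\bigr]+O(w),$$
where the average is over the summands (3), weighted by rank.

For large $w$, semistability and Serre duality give $h^2(E(-1))=0$, since $\ell\ge w/k$. We have $c_1^2=d\kappa^2$ and $4c_2-c_1^2=d(3\kappa^2+16\kappa+24)$. Riemann–Roch and the splitting principle give
$$\frac{h^0(E(-1))}{\operatorname{rk}E}\ge\frac d2\operatorname{Av}\bigl[(\kappa\ell/2)^2-\tfrac14(3\kappa^2+16\kappa+24)(A-B)^2\bigr]+O(w),$$
with the average now over monomials. Therefore
$$\operatorname{Av}(\kappa\ell/2-\lambda b)^2\le\tfrac14(3\kappa^2+16\kappa+24)\operatorname{Av}(A-B)^2+O(w).\tag{4}$$

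*Step 4: the averages.* The weights of $\operatorname{Sym}^a$ are $-a,-a+2,\dots,a$. Put $D=\sum_{j\in I}(A_j-B_j)$. For fixed $(\ell_j)$, it follows that
$$\operatorname{Av}a=2\operatorname{Av}|D|+O(1),\qquad\operatorname{Av}a^2=3\operatorname{Av}D^2+O(w).$$
So both sides of (4) are, up to $O(w)$, monomial averages of functions homogeneous of degree two.

Let $w\to\infty$. Up to a common positive factor, these averages become expectations for independent exponential variables $A_j,B_j$ of mean $1/j$. Since $\mathbb E(A-B)^2=2\beta_k$, the right side becomes $\Delta(k)$.

If $r>3$, take $k=3$ and $\lambda=0$. Then (4) gives $\kappa^2(H_3^2+\beta_3/2)\le\Delta(3)$, that is, $291\kappa^2\le49(3\kappa^2+16\kappa+24)$. This is false for $\kappa\ge7$. Hence $r\le3$.

Let $r=2$. Then $\kappa\ell/2-\lambda b=(\kappa-\lambda)\ell/2+\lambda a/2$, with $\mathbb E\ell^2=4H_k^2+2\beta_k$ and $\mathbb Ea^2=6\beta_k$. Each of $A,B$ has the law of the maximum of $k$ independent standard exponentials, with second moment $M_k$. So $\max(A,B)$ has second moment $M_{2k}$, and
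$$\mathbb E(a\ell)=2\,\mathbb E|A^2-B^2|=4(M_{2k}-M_k).$$
The left side of (4) becomes $Q_2(k,\lambda)$.

Let $r=3$. Then $\kappa\ell/2-\lambda b=U+\lambda a/2$, where $U=\kappa\ell_2/2+(\kappa-\lambda)\sum_{j\in I}\ell_j/2\ge0$. For fixed $(\ell_j)$, Jensen's inequality gives $2\mathbb E|D|\ge2\mathbb E|A_1-B_1|=\ell_1$. Also $\mathbb Ea^2-\mathbb E\ell_1^2=6(\beta_k-5/4)$. So the left side is at least
$$\mathbb E(U+\lambda\ell_1/2)^2+\tfrac32\lambda^2(\beta_k-\tfrac54)=Q_3(k,\lambda).$$

In both cases, $\mu_k\le\lambda$ implies $Q_r(k,\lambda)\le\Delta(k)$. ∎

## 4. The linearized equation and an upper bound

A derivation $\delta$ of $K$ over $\mathbb Q$ acts on the coefficients of $\gamma$ and of $F$. This gives $\delta\gamma\in J^\infty T$ and $\delta F\in S_d\otimes K$. Let
$$\mathcal E\subset J^\infty N\oplus(S_d\otimes K)$$
be the space of the resulting pairs $(u,G)$. They satisfy $dF(u)=-G(\gamma)$.

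Put $y_0=y$ and $\vartheta_j=dy_j-y_{j+1}dx\in\Omega_{K/\mathbb Q}$. The Lie derivative along $\partial$ satisfies $\partial\vartheta_j=x'\vartheta_{j+1}$. The forms $dF_\alpha,dx,\vartheta_0,\dots,\vartheta_{r-1}$ are a basis of $\Omega_{K_1/\mathbb Q}$. Since $\vartheta_r(\partial)=0$, the expansion of $\vartheta_r$ in this basis does not involve $dx$. So there are an operator $\mathcal L\in K[\partial]$ of order $r$ and elements $\varphi_\alpha\in K$ with
$$\mathcal L\vartheta_0=\sum\varphi_\alpha\,dF_\alpha .$$

The form $\vartheta_0$ defines a coordinate $\theta$ on $N$, complementary to $dF$. The basis above extends to a basis of $\Omega_{K/\mathbb Q}$ by adding $dx',dx'',\dots$. Hence $\delta F$, the series $\delta x(\tau)$, and the first $r$ coefficients of $\theta(\delta\gamma)$ can be prescribed freely. It follows that $\mathcal E$ is exactly the space of solutions of
$$dF(u)=-G(\gamma),\qquad \mathcal L^\tau\theta(u)=\sum\varphi_\alpha(\tau)G_\alpha.\tag{5}$$
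Here $\mathcal L^\tau$ is obtained from $\mathcal L$ by expanding its coefficients in Taylor series and replacing $\partial$ by $\partial_\tau$.

In particular, $\mathcal E$ is stable under $(u,G)\mapsto(\nabla u,\partial G)$. It surjects onto $S_d\otimes K$, with kernel $\mathcal S\subset J^\infty\nu$ of dimension $r$. Also, $C_k$ annihilates $J^kL$ and the image of $\mathcal S$ in $J^k\nu$.

**Lemma 7.** *For every $v$, $k$ and $G\in S_d$, there is $(u,G)\in\mathcal E$ such that the image of $u$ in $J^kN$ is integral at $v$.*

*Proof.* Let $Z$ be the Zariski closure over $\mathbb Q$ of $\gamma_k$ in the relative jet space $J_k(\mathcal X/\mathcal P)$. Let $Z'\to Z$ be a resolution of singularities. The $O_v$-point $\gamma_k$ lifts to $Z'$ by properness. It lies over the generic point of $\mathcal P$, where $Z'\to\mathcal P$ is smooth. So the tangent vector $G$ lifts to an integral tangent vector of $Z'$. This vector is a derivation $\mathbb Q(Z)\to K$, and any extension of it to $K$ gives the required pair. ∎

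Fix a sufficiently small $\epsilon>0$; it only enters the rounding of integer bounds in §6. By Lemma 4(c), choose $h_0,h_1\in S_1$ with $\int\min(v(h_0),v(h_1))<\epsilon$. Put $s=h_1(p)/h_0(p)$, so $\partial s\neq0$ by Lemma 4(a). Define
$$W=\{u_1-s(\tau)u_0:\ (u_0,h_0G),\,(u_1,h_1G)\in\mathcal E,\ G\in S_{d-1}\otimes K\},\qquad m=\dim_KW.$$
By the first equation in (5), $W\subset J^\infty\nu$.

**Proposition 8.** *If $J+1\le m$, then*
$$\sum_{k\le J}\mu_k^+\le\tfrac12(J+1)(\kappa+1+\rho).$$

*Proof.* The space $W$ is $\nabla$-stable, and $\nabla$ lowers a positive order of vanishing at $\tau=0$ by exactly one. So the orders of the nonzero elements of $W$ are $0,\dots,m-1$. Hence $W\to J^J\nu$ is surjective.

Let $V\subset C_J$ be any subspace, and let $V^\perp\subset J^J\nu$ be its annihilator. Then $V^\perp$ contains the image of $\mathcal S$, and
$$\deg V=\deg V^\perp+(J+1)(\kappa+\rho).\tag{6}$$

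Multiplication by $h_i(\gamma)$ is a morphism $J^J\nu\to J^J(\nu(1))$. Put $V'=h_0(\gamma)V^\perp+h_1(\gamma)V^\perp$. The kernel of $V^\perp\oplus V^\perp\to V'$ has degree at most $0$, because $\mu_{\max}(J^J\nu)<0$. Hence $\deg V'\ge2\deg V^\perp$.

For $G\in S_{d-1}$, choose $(u_i,h_iG)\in\mathcal E$ and consider the class of
$$h_0(\gamma)u_1-h_1(\gamma)u_0\quad\text{in}\quad J^J(\nu(1))/V'.$$
This class does not depend on the choices. By Lemma 7, it is therefore integral at every $v$. These classes span the quotient, by the first paragraph. So the quotient has degree at least $0$, and
$$2\deg V^\perp\le\deg V'\le(J+1)(1-\kappa-\rho).$$
Combine this with (6) and Lemma 5. ∎

It remains to prove that $m$ is large. If $m$ is small, equation (5) has many solutions defined over $K$. We will exclude this by bounding their poles.

## 5. Transversal valuations

Call $v$ *bounded* if $v(\partial g)\ge v(g)$ for all $g$. Call it *transversal* if it is discrete and $\partial\pi$ is a unit for a uniformizer $\pi$.

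**Lemma 9.** *Every $v\in\Omega$ is bounded or transversal.*

*Proof.* Since $\partial O_v\subset O_v$, we always have $v(\partial g/g)\ge-|v(g)|$. Suppose $v(\partial g/g)=-c<0$.

If $0<v(h)<c$ for some $h$, write $g=h^ng_1$ with $|v(g_1)|<c$. Then $v(\partial g/g)>-c$, a contradiction. So $c$ is the least positive value of $v$. Writing $g$ as a unit times a power of $\pi$ gives $v(\partial\pi/\pi)=-c$. ∎

**Proposition 10.** *The following holds for almost every transversal $v$. If $u\in N$, $G\in S_d\otimes K^\partial$ and $(u(\tau),G)\in\mathcal E$, then $u\in N_v$.*

*Proof.* *Step 1: a sufficient condition.* Let $\mathfrak k$ be the residue field of $v$. Reduction of Taylor series embeds $K$ in $\mathfrak k((t))$, with $\partial=d/dt$ and $v$ proportional to $\operatorname{ord}_t$.

If $v$ is trivial on $K_1$, put $\sigma=t$. Otherwise choose $\varpi\in K_1^*$ with $v(\varpi)>0$. After a finite extension of $\mathfrak k$, choose a parameter $\sigma$ with $\sigma^e=\varpi$ for some $e\ge1$. In this second case, let $\mathfrak k_0\subset\mathfrak k$ be the field generated by the $\sigma$-coefficients of all elements of $K_1$.

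The solutions $(\theta,G)\in\mathfrak k((\sigma))\times(S_d\otimes\mathfrak k)$ of $\mathcal L\theta=\sum\varphi_\alpha G_\alpha$ form a $\mathfrak k$-space of dimension at most $r+n_d$.

Let a derivation $\delta$ of $\mathfrak k$ act on the $\sigma$-coefficients. The commutator $[\delta,\partial]$ is a multiple of $\partial$, so $\partial(\vartheta_j(\delta))=x'\vartheta_{j+1}(\delta)$. Hence $(\vartheta_0(\delta),\delta F)$ is a solution. The corresponding normal vector is the class of $\delta p$. It is integral, since $\delta$ preserves $\mathfrak k[[\sigma]]$. The conclusion therefore holds at $v$ whenever these solutions span a space of dimension $r+n_d$.

The solution attached to $\delta$ is zero only if $\delta F$ and all $\vartheta_j(\delta)$ vanish. If $v$ is trivial on $K_1$, then $K_1$ embeds in $\mathfrak k$. So $\delta F$ and the constant terms of $\vartheta_0(\delta),\dots,\vartheta_{r-1}(\delta)$ are arbitrary, and the dimension is $r+n_d$.

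In the second case, a derivation giving the zero solution is proportional to $\partial$ on $K_1$. It kills $\varpi$, so it kills $K_1$ and hence $\mathfrak k_0$. The dimension is therefore at least $\operatorname{trdeg}_{\mathbb Q}\mathfrak k_0$. It remains to show that the valuations with
$$\operatorname{trdeg}_{K_0}\mathfrak k_0\le r-1\tag{7}$$
lie in a null set.

*Step 2: a recursion.* Fix such a $v$. Choose finitely many generators $g_i\in O_v$ of $K_1/K_0$, with $g_0,\dots,g_r$ algebraically independent. The operator $\Theta=\sigma\,d/d\sigma=e\varpi\,d/d\varpi$ preserves $K_1$. So each $g=g_i$ satisfies a polynomial equation $\Psi(g,\Theta g,\Theta^2g,\dots)=0$ over $K_0$.

We put this equation in a classical normal form (compare [10]). Take $\Psi$ of minimal degree, so that its partial derivatives do not all vanish at $g$. Let $q_0$ be the least of their $\sigma$-orders. For $q>q_0$, write $g=\tilde g+\sigma^q\eta$, where $\tilde g$ is the truncation in degrees at most $q$ and $\eta(0)=0$. Expand $\Psi$ at $\tilde g$ and divide by $\sigma^{q+q_0}$. This gives
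$$\chi(\Theta)\eta=\sigma\,\Phi(\sigma,\eta,\Theta\eta,\dots),\tag{8}$$
where $\Phi$ is a polynomial and $\chi(\Theta)=\chi^\circ(\Theta+q)$ for a nonzero polynomial $\chi^\circ$ independent of $q$. For large $q$, the polynomial $\chi=\chi_i$ has no positive integer root.

Let $R\subset\mathfrak k_0$ be the $K_0$-algebra generated by the coefficients of the $\tilde g_i$, filtered by degree in these generators. All coefficients in (8) lie in some $R_{\le c}$, and (8) determines $\eta$ recursively. Thus the embedding of $K_1$ is determined by finitely many data in a finitely generated algebra over the countable field $K_0$. Consequently, **up to scaling, only countably many restrictions $v|_{K_1}$ satisfy (7)**.

Let $\mathcal A_n$ be the $K_0$-span of the fractions
$$b\Big/\prod_{i,\;j\ge1}\chi_i(j)^{e_{ij}},\qquad b\in R_{\le cn},\quad 0\le e_{ij}\le n/j .$$
Then $\mathcal A_n\mathcal A_{n'}\subset\mathcal A_{n+n'}$. By (8) and induction, the coefficient of $\sigma^n$ in $\eta$ lies in $\mathcal A_n$.

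So for any polynomial of degree at most $M$ in $g_0,\dots,g_r$ over $K_0$, the first $n$ coefficients lie in the span of $R_{\le M}\mathcal A_n$. The fractions above have a common denominator of degree $O(n\log n)$. By (7), this span has dimension $O((M+n\log n)^{r-1})$.

*Step 3: an auxiliary polynomial.* Take $n=\lceil M\log M\rceil$. Vanishing to order $n$ imposes $o(M^{r+1})$ linear conditions. For large $M$, there is therefore a nonzero polynomial $P$ of degree at most $M$ in $g_0,\dots,g_r$ with $\operatorname{ord}_\sigma P\ge n$.

Let $\Omega'\subset\Omega$ be the set of valuations whose restriction to $K_1$ is a positive multiple of $\operatorname{ord}_\sigma$. The product formula gives
$$\frac ne\int_{\Omega'}v(\varpi)\le\int v(P)_+=\int(-v(P))_+=O(M).$$
Letting $M\to\infty$ shows that $\Omega'$ is null. By Step 2, countably many such sets cover the valuations satisfying (7). ∎

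## 6. The dimension of $W$

For a nonzero $P\in S_t$, let $N_P$ be the space $N$ with the lattices
$$\{u\in N_v:\ dF(u)\in P\cdot\mathcal O(d-t)_v\}.$$
Its degree is $4-\rho-t$.

**Lemma 11.** *For $t=1,2$, there is a nonzero $P\in S_t$ with $\mu_{\max}(N_P)\le\frac12(5-\rho-t)+\epsilon$.*

*Proof.* By the Euler sequence, $N(-1)$ is spanned by everywhere integral elements. Its degree is $2-\rho$, so $\mu_{\max}(N)\le3-\rho$.

Let $\deg P\le1$. At most one line $\Lambda\subset N_P$ has degree greater than $\frac12\deg N_P$, and such a line is different from $\nu$. Let $\psi(v)\ge0$ be the valuation of the image of a generator of $\Lambda_v$ under $dF/P$. On passing from $N_P$ to $N_{Ph}$, with $h$ linear, the degree of $\Lambda$ drops by $1-\int\min(v(h),\psi)$. By Lemma 4(c), we can choose $h$ so that
$$\mu_{\max}(N_{Ph})\le\max\{\tfrac12\deg N_P,\ \mu_{\max}(N_P)-1+\epsilon\}.$$
Apply this twice, starting with $P=1$. ∎

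**Proposition 12.** *If $r=2$, then $m\ge55$. If $r=2$ and $\rho\ge4/5$, then $m\ge76$. If $r=3$, then $m\ge38$.*

*Proof.* Take $t\in\{1,2\}$ and $P$ as in Lemma 11.

*Step 1: solutions over $K$.* Consider the tuples $(u_0,\dots,u_r,G)$ with
$$G\in P\,S_{d-r-t}\otimes K,\qquad (u_i,h_0^{r-i}h_1^iG)\in\mathcal E .$$
They form a space of dimension $n_{d-r-t}+r(r+1)$. Each of the $r$ differences $u_{i+1}-s(\tau)u_i$ lies in $W$. Let $\mathcal K$ be the subspace on which these differences vanish, and put $n=\dim\mathcal K$. Then
$$rm\ge n_{d-r-t}+r(r+1)-n.\tag{9}$$

An element of $\mathcal K$ is determined by $G$. Indeed, if $G=0$ and $u_0\ne0$, the $u_i=s(\tau)^iu_0$ would be $r+1$ independent elements of $\mathcal S$.

Since $\mathcal K$ is $\nabla$-stable, it has a basis for which $\partial G=0$. For these basis vectors, $\nabla u_i=0$ by the uniqueness just proved. They therefore have $u_0=\xi(\tau)$ with $\xi\in N$. Give $\mathcal K$ the lattices spanned by this basis, so that $\deg\mathcal K=0$.

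The map $u_0:\mathcal K\to J^\infty N$ is injective. Indeed, $u_0=0$ implies $G(\gamma)=0$. The forms of degree $d-r$ with this property make up a $\partial$-stable subspace, which is zero by Lemma 4(a). Fix $k$ large enough that $\mathcal K\to J^kN$ is injective.

Let $\mathcal N$ be the space $N$ with the lattices $\{u:u,\ s^ru\in N_{P,v}\}$. It is the twist of $N_P$ by the $(-r)$-th power of the line bundle generated by $h_0,h_1$. That line bundle has degree between $1-\epsilon$ and $1$. Hence
$$\mu_{\max}(\mathcal N)\le\tfrac12(5-\rho-t)-r+4\epsilon.\tag{10}$$

Let $\mathcal K^\flat$ be the space $\mathcal K$ with the sublattices on which $u_0$ is integral in $J^k\mathcal N$. We claim that
$$\deg\mathcal K^\flat\ge-2r^2.\tag{11}$$

*Step 2: transversal valuations.* At almost every transversal $v$, Proposition 10 shows that $\xi$ and $s^r\xi$ lie in $N_v$. Their images under $dF$ are $P$ times integral elements. So $\xi\in\mathcal N_v$, and $\mathcal K^\flat_v=\mathcal K_v$.

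*Step 3: poles at bounded valuations.* Let $v$ be bounded. Exchanging $h_0,h_1$ and reversing the tuples if necessary, assume $v(s)\ge0$. Split $N_v=\nu_v\oplus\mathcal O(d)_v$ and choose a generator of $\nu_v$.

In the resulting $\nu$-coordinate, equation (5) keeps its form, with new $\mathcal L$ and $\varphi_\alpha$. Scale it so that $\mathcal L=\sum_{i\le r}a_i\partial^i$ is *primitive*, meaning $\min v(a_i)=0$. Lemma 7 for jets of order $r$ then shows that all $\varphi_\alpha$ lie in $O_v$.

Let $\zeta$ be the $\nu$-coordinate of one of the vectors $\xi$, and suppose $\zeta\neq0$. Then $\mathcal L(s^i\zeta)\in O_v$ for $0\le i\le r$. Put $s'=\partial s$ and write
$$\mathcal L\circ\zeta=\sum_{i\le r}b_i\,(s'^{-1}\partial)^i .$$
Applying this operator successively to $1,s,\dots,s^r$ shows that every $b_i$ lies in $O_v$. Since $v$ is bounded, it follows that $\mathcal L\circ\zeta\in s'^{-r}O_v[\partial]$.

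On the other hand, $\partial\mapsto\partial+\partial\zeta/\zeta$ is an automorphism of $O_v[\partial]$. So $\zeta^{-1}\mathcal L\circ\zeta$ is primitive. Therefore
$$v(\zeta)\ge-r\,v(s').$$
By boundedness, the same bound holds for all derivatives of $\zeta$.

*Step 4: removing these poles takes only $r$ conditions.* Take any element of $\mathcal K_v$, and let $Z\in K[[\tau]]$ be the $\nu$-coordinate of its $u_0$. By Step 3, all coefficients of $Z$ have valuation at least $-r\,v(s')$, and $\mathcal L^\tau Z\in O_v[[\tau]]$. The other coordinate of $u_0$ is already integral for $\mathcal N$.

Suppose that the first $r$ coefficients of $Z$ are integral. We show that all of them are. Otherwise, let $c<0$ be the infimum of their valuations. Let $j$ be the largest index for which $a_j$ is a unit, and choose $c'>0$ with $v(a_i)\ge c'$ for $i>j$. By boundedness, all coefficients of
$$\sum_{i\le j}a_i(\tau)\,\partial_\tau^iZ$$
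have valuation at least $\min(0,c+c')$. Since $a_j$ is a unit, solving recursively gives the same bound for every coefficient of $Z$. This contradicts the definition of $c$.

Thus $\mathcal K^\flat_v$ contains the sublattice on which $r$ given linear forms are integral. Each of these forms has valuation at least $-r\,v(s')$ on $\mathcal K_v$. The determinant of $\mathcal K^\flat_v\subset\mathcal K_v$ therefore has valuation at most $r^2v(s')$.

With our convention of replacing $s$ by $1/s$ when necessary, $v(s')\ge0$ is the valuation of $\partial s$ as an element of $s^*T_{\mathbb P^1}$. Its integral over $\Omega$ is at most $2$. This proves (11).

*Step 5: conclusion.* The map $\mathcal K^\flat\to J^k\mathcal N$ is an injective morphism. By (10) and (11),
$$n\bigl(r-\tfrac12(5-\rho-t)-4\epsilon\bigr)\le2r^2 .$$
Since $\epsilon$ is small and $n$ is an integer, (9) and $d\ge11$ give the following bounds.

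| Case | $t$ | $n\le$ | $n_{d-r-t}\ge$ | $m\ge$ |
|---|---|---|---|---|
| $r=2$ | 2 | 16 | 120 | 55 |
| $r=2,\ \rho\ge4/5$ | 1 | 20 | 165 | 76 |
| $r=3$ | 1 | 18 | 120 | 38 |

∎

## 7. Proof of Theorem 2

For $\kappa=7$ we have $\Delta(k)=141.5\,\beta_k$. The following table gives numbers $\lambda_{r,k}$ with $Q_r(k,\lambda_{r,k})>\Delta(k)$. The values of $\Delta$ and $Q_r$ are rounded to two decimals, and every margin exceeds $0.4$.

| $k$ | $\Delta(k)$ | $\lambda_{2,k}$ | $Q_2$ | $\lambda_{3,k}$ | $Q_3$ |
|---|---|---|---|---|---|
| 4 | 201.44 | 1.8 | 202.50 | 2.8 | 201.90 |
| 5 | 207.10 | 2.6 | 208.91 | 3.6 | 209.29 |
| 7 | 213.92 | 3.5 | 215.29 | 4.5 | 214.48 |
| 10 | 219.29 | 4.1 | 222.64 | 5.0 | 220.90 |
| 15 | 223.63 | 4.6 | 228.12 | 5.4 | 225.31 |
| 20 | 225.86 | 4.9 | 228.94 | 5.6 | 227.80 |
| 30 | 228.12 | 5.2 | 231.24 | 5.8 | 231.25 |
| 40 | 229.26 | 5.4 | 229.75 | | |

The function $Q_r$ is homogeneous of degree two in $(\kappa,\lambda)$, while $\Delta(k)/\kappa^2$ decreases with $\kappa$. So for every $\kappa\ge7$, Proposition 6 gives $\mu_k>(\kappa/7)\lambda_{r,k}$ at the tabulated values of $k$. Since $\mu_k$ is nondecreasing, each bound persists for all larger $k$.

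Put $\Sigma_J=(7/\kappa)\sum_{k\le J}\mu_k^+$. Proposition 8 and $\kappa\ge7$ give
$$\Sigma_J\le\tfrac12(J+1)(8+\rho)\qquad\text{whenever }J+1\le m.\tag{12}$$
Recall that $\rho\le4/3$ and $r\in\{2,3\}$.

**Case $r=3$.** Here $m\ge38$, and
$$\Sigma_{37}\ge2.8+2(3.6)+3(4.5)+5(5.0)+5(5.4)+10(5.6)+8(5.8)=177.9 .$$
But (12) gives $\Sigma_{37}\le38\cdot\frac{14}3<177.4$.

**Case $r=2$.** Here
$$\Sigma_{39}\ge1.8+2(2.6)+3(3.5)+5(4.1)+5(4.6)+10(4.9)+10(5.2)=162,$$
so $\Sigma_J\ge162+5.4\,(J-39)$ for $J\ge39$.

* If $\rho\le4/5$, use $m\ge55$. Then $\Sigma_{54}\ge243$, whereas (12) gives $\Sigma_{54}\le242$.
* If $\rho\ge4/5$, use $m\ge76$. Then $\Sigma_{75}\ge356.4$, whereas (12) gives $\Sigma_{75}\le76\cdot\frac{14}3<354.7$.

Every case is contradictory. This proves Theorem 2, and hence Theorem 1. ∎
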